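\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newcommand{\ddb}{\sqrt{-1}\partial\bar{\partial}}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\dr}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\ka}{K\"{a}hler}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[K\"{a}hler-Ricci flow and entire curves]{The K\"{a}hler-Ricci flow on Stein manifolds and entire curves of finite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\dr_0$ be the Levi form of any strictly plurisubharmonic exhaustion of a Stein manifold of dimension $n$, and let $a$ be the infimum of the areas of nonconstant entire curves. We prove that an instantaneously complete \ka-Ricci flow starts from $\dr_0$ and exists on $[0,a/2\pi n)$. Neither a curvature bound nor a background metric is assumed, and the constant is sharp in every dimension. This extends the existence time of Giesen and Topping to higher dimensions. The same estimate shows that a smooth affine variety whose log canonical class is not pseudoeffective is covered by affine lines.
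\end{abstract}

\maketitle

\section{Introduction}

Giesen and Topping \cite{GT} proved that every metric on a noncompact Riemann surface is the initial value of a Ricci flow which is complete at all positive times, and Topping \cite{To} proved that this flow is unique. It exists forever, except on a plane of finite area, where its lifetime is proportional to the area. Thus in complex dimension one the only obstruction to the flow is a copy of $\C$ with finite area.

In higher dimensions the equation is the \ka-Ricci flow
\begin{equation}\label{eq:krf}
\partial_t\dr=-\Ric(\dr),\qquad \dr(0)=\dr_0,
\end{equation}
where $\Ric(\dr)=-\ddb\log\det g$. Building on the complete metrics of Cheng-Yau and Mok-Yau \cite{CY,MY} and on Chau's work \cite{Ch}, Ge, Lin and Shen \cite{GLS} constructed instantaneously complete solutions on strictly pseudoconvex domains, and on manifolds with a complete background metric of bounded curvature and negative Ricci curvature. They asked for an existence theory on general Stein manifolds. They proposed to take a limit of flows on exhausting domains, and identified the compactness of these flows as the difficulty.

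Later existence results \cite{HLT,CL,Le} still rely on a complete reference metric satisfying curvature conditions, as does the formula of Lott and Zhang \cite{LZ} for the maximal time. Ganguly \cite{Ga} recently treated relatively compact Stein domains, and Huang and Peng \cite{HP} proved uniqueness for a class of instantaneously complete flows. On a general Stein manifold there is no suitable reference metric, and the flow may stop in finite time.

In this paper we show that the obstruction is the same as on surfaces. We call a \ka\ metric $\dr_0$ on a Stein manifold $M$ \emph{tame} if there are a smooth plurisubharmonic exhaustion $\rho\ge0$ and a smooth function $\psi$ with
\begin{equation}\label{eq:tame}
\dr_0+\ddb\psi\ge0,\qquad \psi\le-\rho .
\end{equation}
The Levi form of any strictly plurisubharmonic exhaustion $\rho\geq 0$ is tame (take $\psi=-\rho$), and so is every larger \ka\ metric, exact or not. A tame metric may be incomplete, may have finite volume, and may have arbitrarily large curvature. Put
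\[
a=\inf\Big\{\int_\C f^*\dr_0\ :\ f:\C\to M\text{ holomorphic and nonconstant}\Big\}\in[0,\infty],
\]
with $\inf\emptyset=\infty$.

\begin{theorem}\label{mainthm1}
Let $\dr_0$ be a tame \ka\ metric on a connected Stein manifold $M$ of dimension $n$, and suppose $a>0$. Then \eqref{eq:krf} has a smooth solution $\dr(t)$ on
\[
M\times\Big[0,\frac{a}{2\pi n}\Big)
\]
which is complete for every $t>0$. It is maximal in the sense that any solution $\dr'$ of \eqref{eq:krf}, complete or not, satisfies $\int_0^t\log(\dr'(s)^n/\dr(s)^n)\,ds\le0$ while both exist. The constant $2\pi n$ is optimal for every $n$.
\end{theorem}

For $n=1$ this is exactly the lifetime in \cite{GT}, whose time variable is half of ours. Let $\dr_{FS}=\ddb\log(1+|z|^2)$ on $\C^N$. An entire curve of finite $\dr_{FS}$-area is polynomial, and its area is $2\pi$ times its degree. Hence we obtain:

\begin{corollary}
If a Stein manifold contains no nonconstant entire curve, then every tame metric on it starts an instantaneously complete flow that exists for all time. If $M\subset\C^N$ is a closed complex submanifold and $\dr_0\ge c\,\dr_{FS}$ with $c>0$, then such a flow exists on $[0,c/n)$. It exists for all time unless $M$ contains a polynomial curve.
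\end{corollary}

The estimate behind Theorem \ref{mainthm1} is pointwise: where the approximating metrics collapse, there is an entire curve of controlled area. This has a purely algebraic consequence.

\begin{theorem}\label{mainthm2}
Let $X$ be a smooth connected complex projective variety of dimension $n$, and let $D$ be a simple normal crossing divisor such that $M=X\setminus D$ is affine. Suppose that $K_X+D$ is not pseudoeffective. For an ample line bundle $H$ put
\[
T_H=\sup\{t>0: H+t(K_X+D)\text{ is pseudoeffective}\}<\infty .
\]
Then every point of $M$ lies on the image of a nonconstant morphism $\mathbb{A}^1\to M$ whose extension $\mathbb{P}^1\to X$ has $H$-degree at most $nT_H$.
\end{theorem}

This is the affine counterpart of the uniruledness criterion of Miyaoka-Mori and Boucksom-Demailly-P\u{a}un-Peternell \cite{MM,BDPP}. For surfaces, the existence of the affine lines goes back to Miyanishi-Sugie \cite{MS} and Keel-McKernan \cite{KM}. In higher dimensions it is the affine case of the log uniruledness problem of \cite{KM}, with non-pseudoeffectivity in place of negative log Kodaira dimension. The cone theorems of \cite{LuZ,Sv} produce affine lines which may lie in $D$. We do not know an earlier proof of Theorem \ref{mainthm2} for $n\ge3$.

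We follow the exhaustion scheme proposed in \cite{GLS}, and two estimates are needed. The first is a lower bound for the volume forms, proved by varying almost extremal holomorphic discs. The device of varying a disc along a frame which is unitary on its boundary, and of reading off the Ricci curvature from the determinant of that frame, is due to OpenAI's proof of Kobayashi's ampleness conjecture \cite{OAI}. See \cite{Zh} for a volume Schwarz lemma extracted from it, and \cite{LSWZ} for disc functionals applied to rational curves. Here there is no hyperbolicity, so the derivatives of discs are unbounded. We balance their growth against the $\dr_0$-area, and this gives the sharp constant.

The second estimate gives compactness and completeness together. As in \cite{MY} we look for an exhaustion with bounded gradient. We obtain it from the heat equation, by combining Perelman's $\mathcal F$-functional \cite{Pe} with a growth argument in the spirit of Domar \cite{Do}.

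\section{The heat kernel and a parabolic growth estimate}

We write $\Delta=g^{i\bar j}\partial_i\partial_{\bar j}$, $|\nabla F|^2=g^{i\bar j}F_iF_{\bar j}$ and $R=\tr_\dr\Ric(\dr)$. In this section $\dr(t)$, $t\in[t_0,S]$, is a complete \ka-Ricci flow on an $n$-dimensional manifold, with $t_0\geq0$ and with bounded curvature and bounded derivatives of curvature. A function is \emph{admissible} if it is bounded together with all its derivatives.

Fix $(x,t)$. For $s<t$ let $d\nu_s=\mathcal K(x,t;\cdot,s)\,\dr(s)^n$ be the probability measure given by the heat kernel. We use three standard facts. First, for admissible $F$,
\begin{equation}\label{eq:duhamel}
\frac{d}{ds}\int F\,d\nu_s=\int(\partial_s-\Delta)F\,d\nu_s,\qquad \lim_{s\uparrow t}\int F\,d\nu_s=F(x,t).
\end{equation}
Second, if $\heat G=0$ then $\heat|\nabla G|^2\le0$. Third,
\begin{equation}\label{eq:fisher}
\int\big(|\nabla\log \mathcal K|^2+R\big)\,d\nu_s\le\frac{n}{t-s}.
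\end{equation}
Inequality \eqref{eq:fisher} is Perelman's bound for the $\mathcal F$-functional \cite[\S1]{Pe}; see also \cite[Proposition 5.13]{Ba}. The heat kernel estimates which justify it, and the integrations by parts below, on noncompact flows of this kind are in \cite{CTY}.

\begin{proposition}\label{prop-growth}
Suppose that $R\ge-A$ for a constant $A\geq0$, and that $Z\ge1$ and $h$ are admissible functions with
\[
\Delta Z\le A,\qquad \partial_tZ\le A,\qquad \heat Z\ge-A,\qquad 0\le h\le Z,\qquad \heat h\le0 .
\]
Let $G$ be the bounded solution of the heat equation with $G(t_0)=\log Z(t_0)$, and let $t_0<t_1<S$. There are constants $B,C,\lambda$ depending only on $n,A,t_0,t_1,S$ such that for $t\in(t_1,S]$,
\[
0\le G\le\log(Z+AS),\qquad |\nabla G|^2\le B,\qquad h\le C(t-t_1)^{-\lambda}e^{\lambda G}.
\]
\end{proposition}

\begin{proof}
Put $w=\log Z\ge0$, so that $G(x,t)=\int w\,d\nu_{t_0}$. The first assertion follows from Jensen's inequality, \eqref{eq:duhamel} and $\heat Z\ge-A$.

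Since $Z\ge1$, we have $\Delta w+|\nabla w|^2\le A$ and $\partial_tw\le A$. Put
\[
I=\int|\nabla\log \mathcal K|^2d\nu_s,\qquad X=\int|\nabla w|^2d\nu_s,\qquad Y=-\int\Delta w\,d\nu_s .
\]
Then $X\le A+Y$, and integration by parts gives $Y\le(X+I)/2$. Hence $X\le2A+I$ and $Y\le A+I$, while $I\le A+n/(t-s)$ by \eqref{eq:fisher}. Taking $s=t_0$ and using that $|\nabla G|^2$ is a subsolution, we get
\[
|\nabla G|^2\le B:=3A+\frac{n}{t_1-t_0}\qquad\text{for }t\ge t_1 .
\]
Moreover $\frac{d}{ds}\int w\,d\nu_s\le A+Y\le3A+n/(t-s)$. Therefore, for $0<\tau<t-t_0$,
\begin{equation}\label{eq:logZ}
\int\log Z\,d\nu_{t-\tau}\le G(x,t)+3AS+n\log\frac{S}{\tau}.
\end{equation}

Set $c_0=(8e^{2BS})^{-2}$ and $\lambda=n/c_0\geq 2$. The number
\[
Q=\sup_{t\ge t_1}\ (t-t_1)^\lambda e^{-\lambda G}h
\]
is finite, and we may assume that it is positive. Choose $(x,t)$ at which this function is at least $Q/2$. Put $L=h(x,t)$, $\sigma=t-t_1$, $\tau=\sigma/\lambda^2$ and $\nu=\nu_{t-\tau}$.

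By the gradient bound, $e^{2\lambda G+4\lambda^2Bt}$ is a supersolution of the heat equation for $t\ge t_1$. Hence $\|e^{\lambda G}\|_{L^2(\nu)}\le e^{2BS}e^{\lambda G(x,t)}$. Since $(1-\lambda^{-2})^{-\lambda}\le2$, the definition of $Q$ gives
\[
\|h\|_{L^2(\nu)}\le Q(\sigma-\tau)^{-\lambda}\|e^{\lambda G}\|_{L^2(\nu)}\le4e^{2BS}L .
\]
As $h$ is a subsolution,
\[
L\le\int h\,d\nu\le\frac L2+\|h\|_{L^2(\nu)}\,\nu(h>L/2)^{1/2}.
\]
Thus $\nu(h>L/2)\ge c_0$. Because $h\le Z$ and $\log Z\geq0$, inequality \eqref{eq:logZ} yields
\[
c_0\log\frac L2\le G(x,t)+3AS+n\log\frac{\lambda^2S}{\sigma}.
\]
This says $L\le Ce^{G(x,t)/c_0}\sigma^{-\lambda}$. Since $G\ge0$ and $\lambda\ge1/c_0$, we conclude that $Q\le2\sigma^\lambda e^{-\lambda G(x,t)}L\le2C$.
\end{proof}

\section{Holomorphic discs and metrics on strictly pseudoconvex domains}

From now on $\dr_0$ is tame, with $\rho$ and $\psi$ as in \eqref{eq:tame}. Embed $M$ as a closed submanifold of $\C^N$. Let $\dr_E$ be the induced Euclidean metric, and put $\mu=\dr_E^n$ and $\theta=-\Ric(\dr_E)\ge0$. Choose regular values $r_k^2\nearrow\infty$ of $|z|^2$, and let $\Omega_k$ be the component of $M\cap\{|z|<r_k\}$ containing a fixed base point. These domains are strictly pseudoconvex and exhaust $M$.

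We recall some results of Cheng and Yau \cite{CY}. On $\Omega_k$ put $\varphi=|z|^2-r_k^2$ and
\begin{equation}\label{eq:model}
\bar\dr=-\ddb\log(-\varphi)=\frac{\dr_E}{-\varphi}+\frac{\sqrt{-1}\partial\varphi\wedge\bar\partial\varphi}{\varphi^2}.
\end{equation}
This metric is complete. Every point is the center of a holomorphic chart of uniform size in which the coefficients of $\bar\dr$ are uniformly positive and uniformly bounded in every $C^m$. Call a tensor admissible if its coefficients have such bounds in these charts. Tensors smooth on $\overline\Omega_k$ are admissible, and so is $\log\big((-\varphi)^{n+1}\bar\dr^n/\mu\big)$.

By \cite[Theorem 4.4]{CY}, if $\dr_*$ is an admissible \ka\ metric uniformly equivalent to $\bar\dr$, $F$ is admissible and $T>0$, then $(\dr_*+T\ddb v)^n=e^{v+F}\dr_*^n$ has an admissible solution $v$ whose metric is uniformly equivalent to $\bar\dr$. Take $\dr_*=\dr_0+T\theta+T(n+1)\bar\dr$, choose $F$ by $e^F\dr_*^n=(-\varphi)^{-n-1}\mu$, and put $\hat u_k=v-(n+1)\log(-\varphi)$. We obtain a complete metric on $\Omega_k$ with
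\begin{equation}\label{eq:twisted}
\hat\dr_k=\dr_0+T\theta+T\ddb\hat u_k,\qquad \hat\dr_k^n=e^{\hat u_k}\mu,\qquad \Ric(\hat\dr_k)=\frac{\dr_0-\hat\dr_k}{T}.
\end{equation}
Replacing $\dr_0$ by $0$ and $T$ by $1$ gives the \ka-Einstein metric $\beta_k=\theta+\ddb u_k$, with $\beta_k^n=e^{u_k}\mu$. Both $\hat u_k$ and $u_k$ tend to $+\infty$ at $\partial\Omega_k$. For $j<k$, the function $\hat u_k-\hat u_j$ has a maximum in $\Omega_j$, where $\hat\dr_k\le\hat\dr_j$. Hence $\hat u_k$ decreases in $k$. The aim of this section is to bound it from below.

A \emph{disc} is a map $f$ holomorphic near the closed unit disc $\overline\D$. For a closed real $(1,1)$-form $\alpha$ put
\[
P_\alpha(f)=\frac1{2\pi}\int_\D\log\frac1{|\zeta|^2}\,f^*\alpha .
\]
If $f^*\alpha=\ddb\Psi$, then Jensen's formula reads $P_\alpha(f)=\oint\Psi-\Psi(0)$, where $\oint$ denotes the mean over the circle. For a compact set $K\subset M$, let $a(K)\ge a$ be the infimum of the $\dr_0$-areas of nonconstant entire curves $f$ with $f(0)\in K$.

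\begin{lemma}\label{lem-area}
If $0<b<a(K)/2\pi$, there is a constant $C$ such that every disc $f$ in $M$ with $f(0)\in K$ satisfies
\[
P_{\dr_0}(f)\ge b\log\big(1+|f'(0)|_E^2\big)-C .
\]
\end{lemma}

\begin{proof}
The function $m_f(r)=P_{\dr_0}(f(r\,\cdot))$ is nonnegative and tends to $0$ as $r\to0$. It is convex in $\log r^2$, with slope $\frac1{2\pi}\int_{|\zeta|<r}f^*\dr_0$. By \eqref{eq:tame}, the mean of $\rho\circ f$ over $|\zeta|=r$ is at most $m_f(r)-\psi(f(0))$. Since $\rho\circ f$ is subharmonic and nonnegative,
\begin{equation}\label{eq:normal}
\sup_{|\zeta|\le r/2}\rho\circ f\le3\big(m_f(r)-\psi(f(0))\big).
\end{equation}
In particular, by Cauchy's estimate, $m_f(r)\le1$ and $f(0)\in K$ imply $|f'(0)|_E\le C_K/r$.

Suppose that the lemma fails for $f_j$ with $C=j$. Then $|f_j'(0)|_E\to\infty$. So for large $j$ there is $s_j\in(0,1)$ with $m_{f_j}(s_j)=1$, and $|f_j'(0)|_E\le C_K/s_j$. Thus $s_j\to0$, and $m_{f_j}(1)\le b\log s_j^{-2}$ for large $j$. Put $g_j(\zeta)=f_j(s_j\zeta)$. By convexity,
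\[
m_{g_j}(1)=1,\qquad m_{g_j}(r)\le1+b\log r^2\quad(1\le r\le1/s_j).
\]
By \eqref{eq:normal} and Montel's theorem, a subsequence converges to an entire curve $g$ in $M$ with $g(0)\in K$ and the same two properties. The first shows that $g$ is nonconstant, and the second that its area is at most $2\pi b<a(K)$. This is a contradiction.
\end{proof}

Next we deform discs. Let $\Pi$ be a holomorphic retraction onto $M$ of a neighborhood of $M$ in $\C^N$ \cite{DG}. The size of the deformation below does not depend on the disc, and for this reason we will not need an exact extremal.

\begin{lemma}\label{lem-deform}
For each $k$ there is $\delta\in(0,1)$ with the following property. Let $f$ be a disc in $\Omega_k$, and let $e$ be a holomorphic section of $f^*TM$ near $\overline\D$ with $|e|^2_{\hat\dr_k}\le2$ on $\partial\D$. Then $\delta|e(0)|_E\le1$, and for $|\tau|\le\delta$ the map $f_\tau(\zeta)=\Pi(f(\zeta)+\tau\zeta e(\zeta))$ is a disc in $\Omega_k$ with $f_\tau(0)=f(0)$ and $f_\tau'(0)=f'(0)+\tau e(0)$. Moreover
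\begin{equation}\label{eq:second}
\oint_{|\tau|=\delta}P_{\hat\dr_k}(f_\tau)\le P_{\hat\dr_k}(f)+3\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof depend on $k$ but not on $f$ or $e$. Let $x\in\Omega_k$, $d=-\varphi(x)$, and $\xi\in T_xM$ with $|\xi|^2_{\hat\dr_k}\le2$. By \eqref{eq:model}, $|\xi|_E^2\le Cd$ and $|\partial\varphi(\xi)|\le Cd$. For $\gamma(\tau)=\Pi(x+\tau\xi)$ and small $|\tau|$, Taylor's formula gives
\[
|\varphi(\gamma(\tau))+d|\le C|\tau|d,\qquad |\gamma'|_E^2\le Cd,\qquad|\partial\varphi(\gamma')|\le Cd .
\]
So on a disc of uniform radius, $\gamma$ stays in $\Omega_k$ and has bounded $\bar\dr$-speed. On a smaller disc of uniform radius it stays in the chart centered at $x$. Cauchy's estimates in that chart and the admissibility of $\hat\dr_k$ show that $|\gamma'|^2_{\hat\dr_k}$ is uniformly Lipschitz near $\tau=0$. Hence $|\gamma'(\tau)|^2_{\hat\dr_k}\le3$ for $|\tau|\le\delta$, with $\delta$ independent of $x$ and $\xi$.

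We have $|e|_E\le C$ on $\partial\D$, hence on $\overline\D$. After decreasing $\delta$, we get $\delta|e(0)|_E\le1$, and $f_\tau$ is defined near $\overline\D$ for $|\tau|\le\delta$. By the previous paragraph $f_\tau(\partial\D)\subset\Omega_k$, so $f_\tau(\overline\D)\subset\Omega_k$ by the maximum principle for $|z|^2$. The formulas at $\zeta=0$ hold because $d\Pi$ is the identity on $TM$.

Write the pullback of $\hat\dr_k$ by $(\zeta,\tau)\mapsto f_\tau(\zeta)$ as $\ddb\Psi$ near the closed bidisc. Then
\[
P_{\hat\dr_k}(f_\tau)=\oint_{|\zeta|=1}\Psi(\zeta,\tau)-\Psi(0,\tau).
\]
The last term is harmonic in $\tau$ because $f_\tau(0)$ is fixed, and $\Psi_{\tau\bar\tau}\le3$ when $|\zeta|=1$. This proves \eqref{eq:second}.
\end{proof}

Now we can prove the main estimate.

\begin{proposition}\label{prop-volume}
Let $K\subset M$ be compact and $0<T<a(K)/2\pi n$. There is a constant $C$, independent of $k$, such that $\hat u_k\ge-C$ on $K$ whenever $K\subset\Omega_k$.
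\end{proposition}

\begin{proof}
Choose $b,\eta>0$ with $nT+2\eta<b<a(K)/2\pi$. Below, $C$ is independent of $k$ and of the point $p\in K$. On the Euclidean vector space $T_pM$ define
\[
y(v)=\log(1+|v|_E^2),\qquad w=\eta\big(2y-\log(1+y)\big).
\]
Then $0\le w\le2\eta y$. As a function of $y$, $w$ has $w'\ge w''=\eta(1+y)^{-2}$. Since $\ddb y\ge0$ and $\ddb y+\sqrt{-1}\partial y\wedge\bar\partial y=e^{-y}\ddb|v|_E^2$, it follows that
\begin{equation}\label{eq:levi}
\ddb w\ge\eta\,e^{-y}(1+y)^{-2}\,\ddb|v|_E^2 .
\end{equation}

On discs in $\Omega_k$ with $f(0)=p$ consider
\[
J(f)=w(f'(0))-P_{\hat\dr_k}(f).
\]
It is bounded above because $\Omega_k$ is bounded, and it vanishes on the constant disc. With $\delta$ from Lemma \ref{lem-deform}, choose $f$ such that $J(f)\ge\sup J-\delta^2$. Write $v=f'(0)$ and $y=y(v)$. Since $J(f)\ge-1$, Lemma \ref{lem-area} gives
\begin{equation}\label{eq:balance}
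P_{\dr_0}(f)-P_{\hat\dr_k}(f)\ge(b-2\eta)y-C .
\end{equation}

The bundle $f^*TM$ is holomorphically trivial near $\overline\D$. By matrix spectral factorization, it has a frame which is continuous on $\overline\D$, holomorphic in $\D$ and $\hat\dr_k$-unitary on $\partial\D$ (see \cite{WM}; a proof in this form is in \cite{OAI}). Dilate its coefficient matrix slightly and multiply by $\sqrt{3/2}$. This gives a holomorphic frame $e_1,\dots,e_n$ near $\overline\D$ whose Gram matrix $\Gamma$ for $\hat\dr_k$ satisfies $I\le\Gamma\le2I$ on $\partial\D$. We have $\ddb\log\det\Gamma=-f^*\Ric(\hat\dr_k)$. So Jensen's formula and \eqref{eq:twisted} give
\begin{equation}\label{eq:det}
\log\det\Gamma(0)\ge\frac{P_{\dr_0}(f)-P_{\hat\dr_k}(f)}{T}.
\end{equation}

Apply Lemma \ref{lem-deform} to $e_j$. Since $J(f_\tau)\le J(f)+\delta^2$,
\[
\oint_{|\tau|=\delta}w(v+\tau e_j(0))-w(v)\le4\delta^2 .
\]
For $|\tau|\le\delta$ we have $y(v+\tau e_j(0))\le y+\log3$. Hence \eqref{eq:levi} bounds the left side below by $C^{-1}\delta^2e^{-y}(1+y)^{-2}|e_j(0)|_E^2$. The factor $\delta^2$ cancels, and
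\[
|e_j(0)|_E^2\le Ce^y(1+y)^2 .
\]
By Hadamard's inequality, $\det\Gamma(0)\le e^{\hat u_k(p)}\prod_j|e_j(0)|_E^2$. Together with \eqref{eq:balance} and \eqref{eq:det}, this gives
\[
\hat u_k(p)\ge\Big(\frac{b-2\eta}{T}-n\Big)y-2n\log(1+y)-C .
\]
The coefficient of $y$ is positive, so the right side is bounded below for $y\ge0$.
\end{proof}

\section{\ka-Ricci flow on Stein manifolds}

In this section we prove Theorem \ref{mainthm1}. Choose $\e_k>0$ so small that on $\overline\Omega_{k-1}$ we have $\e_k\beta_k\le\dr_0$, and both $\e_k\beta_k$ and $\e_k(u_k-\inf u_k)$ have $C^k$ norm at most $1/k$. Let $\dr_k(t)$ be the \ka-Ricci flow on $\Omega_k$ with initial metric $\dr_0+\e_k\beta_k$. The forms $\dr_k(0)-t\Ric(\beta_k)$ are uniformly equivalent to $\bar\dr$ for every $t\geq0$. So by \cite[Theorem 4.1]{LZ} this flow exists for all time, and on bounded time intervals it is admissible and uniformly equivalent to $\bar\dr$; compare \cite[Section 3]{GLS}.

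With $\Phi_k(t)=\int_0^t\log(\dr_k(s)^n/\mu)\,ds$, we have
\begin{equation}\label{eq:cma}
\dr_k(t)=\dr_0+\e_k\beta_k+t\theta+\ddb\Phi_k,\qquad \dot\Phi_k=\log\frac{\dr_k^n}{\mu},\qquad \ddot\Phi_k=-R\le\frac nt .
\end{equation}
The last inequality follows from $\heat R\ge R^2/n$. Fix $0<T<a/2\pi n$, and let $\hat u_k$ be as in \eqref{eq:twisted}. Then $\Phi_k-t\hat u_k$ is admissible. All constants in this section are independent of $k$, and an estimate on a compact set is asserted for all large $k$. We begin with the potentials.

\begin{lemma}\label{lem-C0}
We have $\Phi_k\ge t\hat u_k-nT$ on $\Omega_k\times[0,T]$. For compact $K$ and $t_0>0$, we have $|\Phi_k|\le C$ on $K\times[0,T]$ and $\dot\Phi_k\le C$ on $K\times[t_0,T]$.
\end{lemma}

\begin{proof}
Put $V=\Phi_k-t\hat u_k-n\int_0^t\log(s/T)\,ds$ and $\alpha=(t/T)\hat\dr_k$. By \eqref{eq:twisted} and \eqref{eq:cma}, $\dr_k\ge\alpha+\ddb V$. Hence
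\[
\partial_tV=\log\frac{\dr_k^n}{\alpha^n}\ge n-\tr_{\dr_k}\alpha\ge\Delta V .
\]
As $V$ is bounded and vanishes at $t=0$, we get $V\ge0$. This is the first assertion. With Proposition \ref{prop-volume}, it bounds $\Phi_k$ below on $K$.

Fix $j$ with $K\subset\Omega_j$, and let $k>j$. The function $\Phi_k-(t+1)u_j-C't$ attains its maximum on $\Omega_j\times[0,T]$. If this happens at $t>0$, then at that point $\dr_k\le2\dr_0+(t+1)\beta_j\le C_j\beta_j$, and so $\dot\Phi_k\le u_j+n\log C_j$. This is impossible for $C'>n\log C_j$. So the maximum is attained at $t=0$, which gives the upper bound for $\Phi_k$.

Finally, \eqref{eq:cma} gives $\dot\Phi_k(t)\le\dot\Phi_k(s)+n\log2$ for $s\in[t/2,t]$. Averaging over $s$ bounds $\dot\Phi_k$.
\end{proof}

The next lemma provides exhaustion functions with uniformly bounded gradient.

\begin{lemma}\label{lem-exhaustion}
Let $0<t_2<S<T$. There are solutions $G_k$ of the heat equation of $\dr_k(t)$ on $\Omega_k\times[t_2,S]$ such that
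\[
|\nabla G_k|\le C,\qquad \rho\le Ce^{\lambda G_k},
\]
and $G_k\le C_K$ on $K\times[t_2,S]$ for every compact set $K$.
\end{lemma}

\begin{proof}
Choose $0<t_0<t_1<t_2$ and put $\kappa=1-S/T>0$. On $\Omega_k\times[t_0,S]$ define the admissible function
\[
Z=\Phi_k+(S-t)\dot\Phi_k-S\hat u_k-\kappa\psi+C_0 .
\]
Its first two terms are the familiar combination from \cite{TZ}. By \eqref{eq:cma} and Lemma \ref{lem-C0},
\[
\Phi_k(t)+(S-t)\dot\Phi_k(t)\ge\Phi_k(S)-\frac{nS^2}{2t_0}\ge S\hat u_k-C .
\]
By \eqref{eq:tame} we can therefore fix $C_0$ so that $Z\ge1+\kappa\rho$. From \eqref{eq:twisted} and \eqref{eq:cma} we compute
\[
\partial_tZ=-(S-t)R,\qquad \ddb Z=\dr_k-(S-t)\Ric(\dr_k)-\chi,
\]
where
\[
\chi=\e_k\beta_k+\kappa(\dr_0+\ddb\psi)+\frac ST\hat\dr_k\ge0 .
\]
Since $R\ge-n/t_0$, it follows that
\[
\partial_tZ\le\frac{nS}{t_0},\qquad\Delta Z\le n+\frac{nS}{t_0},\qquad\heat Z=\tr_{\dr_k}\chi-n\ge-n .
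\]
The function $h=\kappa\rho$ is admissible, and it is a subsolution because it is plurisubharmonic. So Proposition \ref{prop-growth} applies with $A$ independent of $k$, and gives the first two estimates. The third follows from $G_k\le\log(Z+AS)$, because $Z$ is bounded above on $K\times[t_0,S]$ by Lemma \ref{lem-C0} and Proposition \ref{prop-volume}.
\end{proof}

We now use $G_k$ as a cutoff to obtain the Laplacian estimate.

\begin{lemma}\label{lem-C2}
For compact $K$ and $0<t_3<S<T$, we have $C^{-1}\dr_E\le\dr_k(t)\le C\dr_E$ on $K\times[t_3,S]$.
\end{lemma}

\begin{proof}
Take $t_2=t_3/2$ in Lemma \ref{lem-exhaustion}. Let $\eta$ be a smooth function of $G_k$, with values in $[0,1]$, equal to $1$ where $G_k\le C_K$ and to $0$ where $G_k\ge C_K+1$. Then $\eta=1$ on $K$, and $|\nabla\eta|+|\heat\eta|\le C$. Because $\rho\le Ce^{\lambda G_k}$, the support of $\eta$ lies in a fixed domain $\Omega_j$.

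Put $q=\tr_{\dr_k}\dr_E=\sum_i|\nabla z_i|^2$, where $z_i$ are the coordinates of $\C^N$. Then
\[
\heat q=-\sum_i|\nabla\nabla z_i|^2,\qquad |\nabla q|^2\le q\sum_i|\nabla\nabla z_i|^2,\qquad\heat|z|^2=-q .
\]
The Cauchy-Schwarz inequality gives $\heat(\eta^2q)\le Cq$. Hence $(t-t_2)\eta^2q+C_1|z|^2$ is a subsolution for large $C_1$. The maximum principle on $\overline\Omega_j\times[t_2,S]$ bounds it by $C_1r_j^2$. This is the lower bound for $\dr_k$. The upper bound follows from it and from $\dr_k^n=e^{\dot\Phi_k}\mu\le C\mu$.
\end{proof}

By the interior estimates of Sherman and Weinkove \cite{SW}, Lemma \ref{lem-C2} gives uniform bounds for all derivatives of $\dr_k$ on compact subsets of $M\times(0,T)$.

Near $t=0$ we use pseudolocality \cite{Pe}, in the form of \cite{Lu}. It states that if a complete Ricci flow of bounded curvature initially has $|Rm|\le r^{-2}$ on $B(x,r)$, and this ball has volume at least $v_0r^{2n}$, then $|Rm|(x,t)\le(\e r)^{-2}$ for $t\le(\e r)^2$, where $\e=\e(n,v_0)$. Since $\dr_k(0)\to\dr_0$ in $C^\infty_{loc}$, the curvature of $\dr_k$ is uniformly bounded on $K\times[0,t_K]$ for some $t_K>0$. Shi's local estimates with initial derivative bounds \cite[Theorem 3.29]{MT} then control all derivatives up to $t=0$.

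As $T<a/2\pi n$ was arbitrary, a diagonal argument gives a subsequence which converges in $C^\infty_{loc}$ to a solution $\dr(t)$ of \eqref{eq:krf} on $M\times[0,a/2\pi n)$.

\begin{proposition}
The metric $\dr(t)$ is complete for $t>0$, and the solution is maximal in the sense of Theorem \ref{mainthm1}.
\end{proposition}

\begin{proof}
Fix $t>0$ and $p\in M$, and choose $t_2<t<S<T$. If $x$ is joined to $p$ by a path of $\dr(t)$-length less than $\ell$, then the same path has $\dr_k(t)$-length less than $\ell$ for large $k$ in the subsequence. Lemma \ref{lem-exhaustion} gives $G_k(x,t)\le C(1+\ell)$, and so $\rho(x)\le Ce^{\lambda C(1+\ell)}$. Thus the balls of $\dr(t)$ are relatively compact, which is completeness.

Let $\dr'$ be another solution and $\Phi'=\int_0^t\log(\dr'^n/\mu)\,ds$. For $\eta>0$ consider
\[
W=\Phi_k+\e_k(u_k-\inf u_k)-\Phi'+\eta t
\]
on a compact time interval. This function is nonnegative at $t=0$ and tends to $+\infty$ at $\partial\Omega_k$. At a minimum with $t>0$ we would have $\dr_k-\dr'=\e_k\theta+\ddb W\ge0$, and hence $\partial_tW\ge\eta>0$, which is impossible. So $W\ge0$. Letting $\eta\to0$ and $k\to\infty$ gives $\Phi'\le\int_0^t\log(\dr^n/\mu)\,ds$.
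\end{proof}

It remains to show that the constant is optimal. Take $M=\C^n$ and $\dr_0=\dr_{FS}$, so that $a/2\pi n=1/n$. Any solution can be written as $\ddb\Psi$, with $\dot\Psi=\log((\ddb\Psi)^n/\mu)$ and $\Psi(0)=\log(1+|z|^2)$. On the ball $\{|z|<r\}$ the \ka-Einstein potential is
\[
u=\log\frac{(n+1)^nr^2}{(r^2-|z|^2)^{n+1}}.
\]
The function
\[
\log(1+r^2)+(t+1)u-u(0)+n\int_0^t\log(1+s)\,ds
\]
solves the same equation as $\Psi$, dominates it at $t=0$, and tends to $+\infty$ at the boundary. By the comparison argument just used,
\[
\Psi(0,t)\le\log(1+r^2)-nt\log r^2+C(t).
\]
Letting $r\to\infty$ shows that no solution, complete or not, exists beyond $t=1/n$. This completes the proof of Theorem \ref{mainthm1}.

\section{Affine lines on affine varieties}

In this section we prove Theorem \ref{mainthm2}. Embed $M$ in $\C^N$ by regular functions, and let $\dr_0$ be the restriction to $M$ of a \ka\ form on $X$ in the class $2\pi c_1(H)$.

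This metric is tame. Indeed, let $\sigma$ be the section defining $D$, with a smooth Hermitian norm. For small $c>0$ we have $\dr_0+c\ddb\log|\sigma|^2\ge0$ on $M$. The coordinates have poles of finite order along $D$, so $\log(1+|z|^2)\le-m\log|\sigma|^2+C$ for some $m>0$. Thus \eqref{eq:tame} holds with $\rho=(c/m)\log(1+|z|^2)$ and $\psi=c\log|\sigma|^2-cC/m$.

\begin{lemma}\label{lem-psef}
If $p\in M$ and $0<T<a(\{p\})/2\pi n$, then $H+T(K_X+D)$ is pseudoeffective.
\end{lemma}

\begin{proof}
By Proposition \ref{prop-volume}, the decreasing limit $\hat u=\lim\hat u_k$ is finite at $p$. As $M$ is connected, $\hat u$ is quasi-plurisubharmonic and $\dr_0+T\theta+T\ddb\hat u\ge0$ on $M$.

Near a point of $D$ choose coordinates $w_1,\dots,w_n$, defined near the closed unit polydisc, in which $D=\{w_1\cdots w_l=0\}$. Let $U_\eta\Subset M$ be the part of the open polydisc where $|w_i|>\eta$ for $i\le l$. Let $\beta_\eta$ be its complete product \ka-Einstein metric, with $\Ric(\beta_\eta)=-\beta_\eta$. Then $\dr_0\le C\beta_\eta$ with $C$ independent of $\eta$.

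For large $k$, the function $\log(\hat\dr_k^n/\beta_\eta^n)$ tends to $-\infty$ at $\partial U_\eta$. At its maximum, \eqref{eq:twisted} gives $\hat\dr_k\le\dr_0+T\beta_\eta$. Hence $e^{\hat u}\mu\le(C+T)^n\beta_\eta^n$ on $U_\eta$. As $\eta\to0$, the metric $\beta_\eta$ tends to the product of the Poincar\'e metrics of discs and punctured discs. Therefore, with $dV$ the Euclidean volume form of the chart, the function
\[
\log\frac{|w_1\cdots w_l|^2\,e^{\hat u}\mu}{dV}
\]
is bounded above near the origin. So it extends quasi-plurisubharmonically across $D$. These functions are the local weights of a singular metric on $K_X+D$, whose curvature current $\Theta$ satisfies $\dr_0+T\Theta\ge0$ on $X$.
\end{proof}

By Lemma \ref{lem-psef}, $a(\{p\})\le2\pi nT_H$ for every $p\in M$. An entire curve of finite $\dr_0$-area has Nevanlinna characteristic $O(\log r)$. It therefore extends to a morphism $\mathbb{P}^1\to X$, and its area is $2\pi$ times its $H$-degree. Since degrees are integers, the infimum $a(\{p\})$ is attained. The curve attaining it maps $\mathbb{A}^1$ into $M$ and passes through $p$. This proves Theorem \ref{mainthm2}.

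\section{Further discussions}

Tameness was used twice: to extract entire curves in Lemma \ref{lem-area}, and to make $Z$ dominate a plurisubharmonic exhaustion in Lemma \ref{lem-exhaustion}. It is a growth condition, and it excludes metrics with bounded potentials. So Theorem \ref{mainthm1} complements the results of \cite{GLS,HLT,Ga} on bounded domains and does not contain them. We do not know whether it holds for all \ka\ metrics on Stein manifolds. We have also proved only maximality of the solution, not its uniqueness among all complete ones.

The time $a/2\pi n$ is a lower bound for the lifetime, and it need not be the lifetime itself. On the product of a plane of area $a$ with a disc, the product flow exists until $a/2\pi$. The factor $n$ plays the role of the bound on the length of an extremal ray. This suggests asking whether $M$ must be $\C^n$ when the flow collapses everywhere exactly at time $a/2\pi n$.

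Finally, the retraction $\Pi$ and the maximum principle for $|z|^2$ confine our deformation of discs to Stein manifolds. It would be interesting to extend both theorems to \ka\ manifolds with a plurisubharmonic exhaustion, where rational curves must also be counted.

\end{document}
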